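\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\la}{\longrightarrow}
\newcommand{\sheaf}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[An adjoint criterion for irrationality]{An adjoint criterion for irrationality and the Mori fiber spaces birational to a divisor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth divisor of dimension at least two in a smooth complex projective variety $V$, such that every rational divisor class of $X$ comes from $V$. We prove that if $|2K_V+3X|$ has a member that does not contain $X$, then $X$ is not rational. More precisely, if $X$ is rationally connected and $|kK_V+(k+1)X|$, $k\geq 2$, has such a member, then every Mori fiber space birational to $X$ is a divisor with the same property. This excludes conic bundles if $k\geq 3$ and fibrations in del Pezzo surfaces if $k\geq 7$. The results also hold for 3-folds with terminal quotient points and $cA_j$ points, $j<k$, in any number and position.
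\end{abstract}

\maketitle

\section{Introduction}

A central problem of birational geometry is to decide which Mori fiber spaces are birational to a given one, and in particular whether it is rational. The Sarkisov program~\cite{Cor95,HM13} reduces this to the study of elementary links. Much of the work on 3-fold divisorial contractions, including that of Tziolas on contractions to curves through compound DuVal points~\cite{Tzi07}, was done in order to follow these links. However, even when the local models are known, the links have to be examined one at a time. This has mostly been possible for varieties that are birationally rigid or nearly so.

Iskovskikh and Manin proved in this way that a smooth quartic 3-fold is not rational~\cite{IM71}. Singular quartics and sextic double solids were studied by Mella~\cite{Mel04}, Corti and Mella~\cite{CM04}, and Krylov, Okada, Paemurru and Park~\cite{KOPP24}. Their results allow $cA_1$ points and some worse singularities subject to generality conditions. For standard conic bundles over a surface $S$ with discriminant $\Delta$, Sarkisov proved irrationality when $|4K_S+\Delta|\neq\emptyset$~\cite{Sar82}. Shokurov conjectured that $|2K_S+\Delta|\neq\emptyset$ is enough, and proved it for minimal rational $S$ by using Prym varieties~\cite{Sho83}.

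In this paper we give a condition that passes from a variety to all of its Mori fiber spaces, in any dimension, without any classification of links. Let $X\subset V$ be a smooth rationally connected divisor whose rational divisor classes all come from $V$. The condition is that for some integer $k\geq 2$ the system
\[
|kK_V+(k+1)X|
\]
has a member that does not contain $X$. Theorem~\ref{main} shows that every Mori fiber space $Y\la S$ birational to $X$ is then a relatively ample divisor in a variety $V'\la S$ with canonical singularities such that $kK_{V'}+(k+1)Y\sim 0$. This is impossible for $Y=\PP^n$, $n\geq 2$, and it restricts the fibers of $Y\la S$ in general. Two special cases are the irrationality conjectured by Shokurov, over a base of any dimension, and the irrationality of every smooth hypersurface of dimension $n\geq 3$ and degree at least $2(n+2)/3$.

Theorem~\ref{singular} extends the criterion to singular 3-folds. For instance, a factorial quartic with any collection of $cA_1$, $cA_2$ and $cA_3$ points is not birational to a conic bundle. The same holds for a factorial sextic double solid with any collection of $cA_j$ points, $j\leq 5$.

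The method is to run the Minimal Model Program of $X$ on $V$. Proposition~\ref{normal-form} brings the pair $X\subset V$ to a normal form. Proposition~\ref{ample} shows that every ample class of $X$ then extends to a nef class, after a modification of $V$ away from $X$.

Several ingredients have well known precedents. Contractions of ample divisors were extended to the ambient variety by Sommese~\cite{Som76} and B\u{a}descu~\cite{Bad82}. The comparison of the cones of a variety and of a divisor through the dimension of the fibers of extremal contractions appears in work of Wi\'sniewski~\cite{Wis91} and of de Fernex and Hacon~\cite{dFH11}. The inequality used in Lemma~\ref{not-finite} is Mori's~\cite{Mor88}. Finally, quantum cohomology gives a different approach to irrationality~\cite{KKPY25}, whose applications to smooth varieties may overlap with some of our examples.

\section{Construction of models.}

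We work over $\CC$, with the terminology of~\cite{KM98}. A Mori fiber space is projective, $\QQ$-factorial and terminal. Throughout, $X$ has dimension $n\geq 2$, $k\geq 2$ is an integer, and
\[
c=1+1/k .
\]
Thus $1<c<2$.

\begin{definition}
Let $X$ be a smooth projective variety. An \emph{extension} of $X$ is a projective $\QQ$-factorial klt variety $V$ that contains $X$ as a divisor in its smooth locus. It is called
\begin{enumerate}
\item \emph{full} if the restriction map $N^1(V)_{\QQ}\la N^1(X)_{\QQ}$ is surjective,
\item \emph{balanced} if $V$ has canonical singularities and $kK_V+(k+1)X\sim 0$.
\end{enumerate}
\end{definition}

We use the following results of~\cite[Corollaries 1.3.3, 1.4.2]{BCHM10}. Let $(V,\Theta)$ be a projective $\QQ$-factorial klt pair. If $\Theta$ is big, then the $(K_V+\Theta)$-MMP with scaling of an ample divisor terminates. If $K_V+\Theta$ is not pseudo-effective, then it terminates with a contraction of fiber type.

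Let $V\dashrightarrow V'$ be a birational contraction of projective $\QQ$-factorial varieties, and let $p\colon\tilde V\la V$, $q\colon \tilde V\la V'$ be a common resolution. For a $\QQ$-divisor $M$ with birational transform $M'$, put
\[
\delta(M)=p^*M-q^*M'.
\]
This divisor is $q$-exceptional, is linear in $M$, and depends only on the $\QQ$-linear equivalence class of $M$. If the map is a composition of $M$-negative flips and divisorial contractions, then $\delta(M)\geq 0$. If $M$ is nef, then $\delta(M)\leq 0$ by the negativity lemma. If $\delta(M)\geq 0$, then $M$ and $M'$ have the same volume.

We write $N_\sigma$ for the negative part of the divisorial Zariski decomposition~\cite[Chapter III]{Nak04}. It depends only on the numerical class. If $N$ is nef and $F\geq 0$ is $q$-exceptional, then $N_\sigma(q^*N+F)=F$.

\begin{lemma}\label{not-finite}
Let $V$ be projective, $\QQ$-factorial and klt, and let $X\subset V$ be a prime divisor with $K_V+cX\equiv 0$. Let $f\colon V\la Z$ be the contraction of an extremal ray on which $X$ is positive.
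\begin{enumerate}
\item If $f$ is of fiber type, then its fibers have dimension at least $2$.
\item If $V$ is smooth along $X$, then $f$ contracts a curve contained in $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that the general fiber of $f$ is a curve $C$. Then $C\cong\PP^1$ lies in the smooth locus of $V$, and $2=-K_V\cdot C=c\,(X\cdot C)$. This is impossible because $X\cdot C$ is an integer and $1<c<2$. This shows (1).

Suppose that (2) fails. Since $X$ is $f$-ample and finite over $Z$, all fibers of $f$ have dimension at most one. By (1), $f$ is birational. The vanishing theorems of Kawamata--Viehweg and Grauert--Riemenschneider give $R^1f_*\sheaf_V=R^1f_*\omega_V=0$. Since $R^2f_*$ vanishes on coherent sheaves, $R^1f_*$ also vanishes on all quotients of $\sheaf_V$ and $\omega_V$.

Let $C$ be an irreducible contracted curve. It meets $X$, so $V$ is smooth at its generic point. From $H^1(\sheaf_C)=0$ we get $C\cong\PP^1$. The line bundle $\mathcal L=(\omega_V\otimes\sheaf_C)/\text{torsion}$ has $H^1(\mathcal L)=0$, and hence $\deg\mathcal L\geq -1$. If $rK_V$ is Cartier, there is a nonzero map $\mathcal L^{\otimes r}\la\sheaf_C(rK_V)$. Therefore $K_V\cdot C\geq -1$. But $X$ is Cartier, so $-K_V\cdot C=c\,(X\cdot C)\geq c>1$, a contradiction.
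\end{proof}

The pair $(V,cX)$ is not log canonical. The next lemma shows that we can still run its Minimal Model Program as long as the steps avoid $X$.

\begin{lemma}\label{mmp}
Let $V$ be an extension of $X$, let $G\geq 0$ be a $\QQ$-divisor with $(V,G)$ klt, and let $D$ be an ample $\QQ$-divisor. Put
\[
L=K_V+cX+G,\qquad D_t=(1-t)D+tL .
\]
Let $0<\tau<1$ be a rational number such that $D_\tau|_X$ is ample. Suppose that either
\begin{enumerate}
\item $L$ is $\QQ$-linearly equivalent to an effective $\QQ$-divisor disjoint from $X$, or
\item $K_V+cX\sim_{\QQ}0$.
\end{enumerate}
Then there is a birational contraction $V\dashrightarrow V'$ to an extension of $X$, which is an isomorphism between neighborhoods of $X$, such that $D'_\tau$ is nef, $\delta(D_\tau)\geq 0$ and $\delta(K_V+G)\geq 0$.
\end{lemma}

\begin{proof}
In both cases $D_t$ is big and $D_t|_X$ is ample for $0\leq t\leq\tau$. Choose an integer $m_0>0$ such that $(cX+mD_t)|_X$ is ample for all these $t$ and all $m\geq m_0$. We denote birational transforms by the same letters.

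Suppose that for some rational $t<\tau$ we have a birational contraction $V\dashrightarrow V_t$ to an extension of $X$, which is an isomorphism near $X$, such that $(V_t,G)$ is klt and $D_t$ is nef on $V_t$. We start with $V_0=V$. For rational $m\geq m_0$, the divisor $cX+mD_t$ is big on $V_t$. It is also nef, because it is ample on $X$ and $X$ is nonnegative on curves not contained in $X$. Hence there is an effective $\Theta\sim_{\QQ}cX+mD_t$ such that $(V_t,G+\Theta)$ is klt. Moreover,
\begin{equation}\label{step}
K_{V_t}+G+\Theta\sim_{\QQ}L+mD_t=(m+1)D_{t'},\qquad t'=t+\frac{1-t}{m+1}.
\end{equation}
Take $m=m_0$ if this gives $t'\leq\tau$. Otherwise take the value $m>m_0$ for which $t'=\tau$. An MMP with scaling for~\eqref{step} ends with a model $V_{t'}$ on which $D_{t'}$ is nef.

\textit{Claim:} The exceptional locus of each step is disjoint from $X$.

Assume this for the preceding steps, and let $C$ be a curve contracted by the next one. Then $D_{t'}\cdot C<0$. In case (1), the stable base locus of $D_{t'}$ is disjoint from $X$ on $V$, and hence also on the present model. It contains $C$, so $C\cap X=\emptyset$. In case (2), no contracted curve lies in $X$, because $D_{t'}|_X$ is ample. By Lemma~\ref{not-finite}, $X\cdot C$ is not positive. Hence again $C\cap X=\emptyset$. This proves the claim.

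For the map $V_t\dashrightarrow V_{t'}$ we have $\delta(X)=0$, $\delta(D_{t'})\geq 0$ and $\delta(D_t)\leq 0$. By~\eqref{step},
\[
\delta(K_{V_t}+G)=\delta(L)=(m+1)\delta(D_{t'})-m\delta(D_t)\geq 0 .
\]
In particular $(V_{t'},G)$ is klt. Also $\delta(D_\tau)\geq 0$, since $D_\tau$ is a nonnegative combination of $D_{t'}$ and $L$. Each repetition except the last increases $t$ by at least $(1-\tau)/(m_0+1)$. Hence we reach $t=\tau$ after finitely many repetitions, and we take $V'=V_\tau$.
\end{proof}

\section{Normal Forms.}

\begin{proposition}\label{normal-form}
Let $X$ be rationally connected and let $V$ be a smooth full extension of $X$. Suppose that some $R\in|kK_V+(k+1)X|$ does not contain $X$. Let $W\la X$ be a composition of blow ups with smooth centers. Then $W$ has a full balanced extension.
\end{proposition}

\begin{proof}
\textit{Step 1: We may assume that $W=X$.} Let $g$ be the blow up of $V$ along a smooth irreducible subvariety of codimension $r\geq 2$ in $X$, and let $E$ be the exceptional divisor. The birational transform of $X$ is the blow up of $X$ with the same center, and the new extension is full. The divisor $g^*R+(kr-k-1)E$ is effective and takes the place of $R$.

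\textit{Step 2: We may assume that $R\cap X=\emptyset$.} Let $g\colon V_1\la V$ be the blow up of the scheme $X\cap R$, a complete intersection of codimension $2$, and let $E$ be the exceptional divisor. The divisors $X_1=g^*X-E$ and $R_1=g^*R-E$ are effective, Cartier and disjoint, and $X_1\cong X$. In particular $V_1$ is smooth along $X_1$. Since $K_{V_1}=g^*K_V+E$, we have
\[
kK_{V_1}+(k+1)X_1\sim R_1 .
\]
Choose local analytic coordinates $(x,y)$ in which $X$ is given by $y=0$ and $R$ by $\sigma_0(x)+y\sigma_1(x,y)=0$, with $\sigma_0\neq 0$. Then $V_1\setminus X_1$ is given by
\[
y(w-\sigma_1)=\sigma_0(x),
\]
where $w$ is a new coordinate. Hypersurfaces of the form $uv=\sigma_0(x)$ have canonical singularities~\cite[1.42]{Kol13}. Hence a projective resolution of $V_1$ that is an isomorphism over the smooth locus has the required property.

\textit{Step 3: $N_\sigma(R)=R$.} Adjunction now gives $X|_X\sim -kK_X$. Let $h\colon\PP^1\la X$ be a very free curve. Then $h^*T_X$ and $h^*\sheaf_V(X)$ are ample, and hence so is $h^*T_V$. Moreover, $h^*\sheaf_V(R)$ is trivial.

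Fix a divisor $A$ on $V$, and filter the sections of $mR+A$ by their order of vanishing along $h(\PP^1)$. The leading term of a section of order $j$ is a nonzero section of $\operatorname{Sym}^j(h^*\Omega_V)\otimes h^*\sheaf_V(A)$. Therefore
\[
h^0(V,mR+A)\leq\sum_{j\geq 0}h^0\bigl(\PP^1,\operatorname{Sym}^j(h^*\Omega_V)\otimes h^*\sheaf_V(A)\bigr).
\]
The right hand side is finite and independent of $m$. Thus $\kappa_\sigma(R)=0$, which by~\cite[Proposition V.1.12]{Nak04} is equivalent to $R\equiv N_\sigma(R)$. Since $R\geq N_\sigma(R)$, the two divisors are equal.

\textit{Step 4: Contraction of $R$.} Apply Lemma~\ref{mmp}(1) with $G=0$ and any ample $D$. Here $L\sim_{\QQ}R/k$, so $D_\tau|_X$ is ample for every $\tau<1$. By Step 3 and the definition of $N_\sigma$, we can take $\tau$ so close to $1$ that every component of $R$ appears in $N_\sigma(D_\tau)$. Since $D'_\tau$ is nef and $\delta(D_\tau)\geq 0$, all these components are contracted by $V\dashrightarrow V'$. Hence $kK_{V'}+(k+1)X\sim 0$. The variety $V'$ has canonical singularities because $\delta(K_V)\geq 0$. It is a full extension because the map is an isomorphism near $X$.
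\end{proof}

\begin{proposition}\label{ample}
Suppose that $X$ has a full balanced extension, and let $H$ be an ample $\QQ$-divisor on $X$. Then there is a full balanced extension $V'$ of $X$ and a nef $\QQ$-divisor on $V'$ whose restriction to $X$ is numerically equivalent to $H$.
\end{proposition}

\begin{proof}
Let $V$ be a full balanced extension. Choose $\QQ$-divisors $P_0$, $P_1$ on $V$ such that $P_0$ is ample and $P_1|_X\equiv H$, and put $P_s=(1-s)P_0+sP_1$. There are rational numbers $s_0>1$ and $\eta>0$ such that $P_s|_X$ and $(P_s-\eta X)|_X$ are ample for $0\leq s\leq s_0$. Put
\[
v=\eta\min_{0\leq s\leq s_0}(P_s|_X)^n>0 .
\]

\textit{Claim:} Let $0<s<u\leq s_0$ be rational, and suppose that $P_u$ is big. Then $P_s$ becomes nef on a full balanced extension $V'$ that is isomorphic to $V$ near $X$, and $\operatorname{vol}(P_s)\geq v$.

For small rational $\epsilon>0$ there is an effective $G\sim_{\QQ}\epsilon P_u$ with $(V,G)$ klt. Apply Lemma~\ref{mmp}(2) with $D=P_0$, and with $\tau$ chosen so that $D_\tau$ is $\QQ$-linearly equivalent to a positive multiple of $P_s$. We get a full extension $V'$ on which $P'_s$ is nef and has the same volume as $P_s$. It is balanced because $\delta(K_V)=-c\,\delta(X)=0$.

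Next we show that $P'_s-\eta X$ is nef. Otherwise it is negative on an extremal ray of $\overline{NE}(V')$. Since $P'_s$ is nef, $X$ is positive on this ray. Hence the ray is $K_{V'}$-negative and can be contracted. By Lemma~\ref{not-finite} it contains a curve of $X$. This contradicts the ampleness of $(P_s-\eta X)|_X$. It follows that
\[
\operatorname{vol}(P_s)=(P'_s)^{n+1}\geq\eta\,(P'_s)^n\cdot X\geq v,
\]
as claimed.

The set of $s\in[0,s_0]$ for which $P_s$ is big is a relatively open interval containing $0$. By the claim and the continuity of the volume, it is also closed. Hence $P_{s_0}$ is big, and the proposition is the case $s=1$, $u=s_0$ of the claim.
\end{proof}

\section{The smooth case.}

\begin{theorem}\label{main}
Let $V$ be a smooth projective variety and let $X\subset V$ be a smooth rationally connected divisor of dimension $n\geq 2$ such that $N^1(V)_{\QQ}\la N^1(X)_{\QQ}$ is surjective. Suppose that for some integer $k\geq 2$ the system $|kK_V+(k+1)X|$ has a member that does not contain $X$.

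Let $\phi\colon Y\la S$ be a Mori fiber space birational to $X$. Then $\phi$ extends to a contraction $V'\la S$, where $V'$ is projective, $\QQ$-factorial and canonical, $Y\subset V'$ is a relatively ample divisor, $V'$ is smooth at every smooth point of $Y$, and
\[
kK_{V'}+(k+1)Y\sim 0 .
\]
Moreover,
\begin{enumerate}
\item $X$ is not rational.
\item If the general fiber of $\phi$ is a curve, then $k=2$.
\item If the general fiber of $\phi$ is a del Pezzo surface of degree $d$, then $k=2$ if $d\geq 4$, $k\leq 3$ if $d=3$, $k\leq 4$ if $d=2$, and $k\leq 6$ if $d=1$.
\end{enumerate}
\end{theorem}

We prove this in subsection 4.1, after some examples. The zero divisor is allowed as a member. If $n=3$ and $k\geq 7$, the theorem says that $X$ is \emph{birationally solid}, i.e., every Mori fiber space birational to $X$ has a point as its base.

\begin{example}
Let $\pi\colon X\la S$ be a flat conic bundle with $X$ and $S$ smooth and projective, $\rho(X/S)=1$, and discriminant $\Delta$. Let $\mathcal E=\pi_*\sheaf_X(-K_X)$, let $V=\PP(\mathcal E)$, and let $A$ be the tautological class. Then $V$ is a full extension and $K_V+X\sim -A$. Hence $X\sim 2A+\pi^*M$ with $M=-K_S-\det\mathcal E$. The determinant of the quadratic form gives $\Delta\sim 2\det\mathcal E+3M=M-2K_S$. Therefore
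\[
2K_V+3X\sim\pi^*(2K_S+\Delta),
\]
and $X$ is not rational if $|2K_S+\Delta|\neq\emptyset$.
\end{example}

\begin{example}
Let $X\subset\PP^{n+1}$ be a smooth Fano hypersurface of degree $d$, with $n\geq 3$. The hypothesis of Theorem~\ref{main} is $(k+1)d\geq k(n+2)$. Hence $X$ is not rational if $d\geq 2(n+2)/3$, and it is not birational to a conic bundle if $d\geq 3(n+2)/4$. These are essentially the bounds that Koll\'ar obtained for very general hypersurfaces~\cite{Kol95}.
\end{example}

\begin{remark}
The following rational varieties show that the hypotheses are needed. A plane conic satisfies $2K_V+3X\sim 0$, but has $n=1$. A 3-fold $X_{2,2}$ in a smooth quadric 4-fold satisfies the condition with $k=1$. A cubic surface in $\PP^3$ satisfies it with $k=3$, but the extension is not full. Finally, let $X$ be the exceptional divisor of the blow up of a point on a variety with very ample canonical class. Then $|2K_V+3X|$ is nonempty, but all of its members contain $X$.
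\end{remark}

The embedding of a cubic 3-fold in $\PP^4$ does not satisfy the criterion. It is natural to ask how many other irrational 3-folds escape it.

\begin{question}
Let $X$ be an irrational rationally connected 3-fold that is not birational to a cubic. Does some smooth model of $X$ satisfy the hypotheses of Theorem~\ref{main} with $k=2$?
\end{question}

\subsection{Proof of Theorem~\ref{main}}

\textit{Step 1: Choice of a polarization.} Choose a composition $W\la X$ of blow ups with smooth centers such that the induced map $\pi\colon W\la Y$ is a morphism. Let $E_i$ be the $\pi$-exceptional divisors, and write $K_W=\pi^*K_Y+\sum a_iE_i$, where $a_i>0$. Let $U\subset N^1(W)_{\mathbb R}$ be the set of classes
\[
\mu\Bigl(-K_W+\pi^*\phi^*B+\sum b_iE_i\Bigr),\qquad \mu>0,\quad b_i>0,\quad B\text{ ample on }S,
\]
where $B=0$ if $S$ is a point. Since $Y$ is $\QQ$-factorial and $\rho(Y/S)=1$, the set $U$ is open. It contains an ample class. Indeed, choose $B$ with $-K_Y+\phi^*B$ ample and $e_i$ with $-\sum e_iE_i$ $\pi$-ample, and take $b_i=a_i-\epsilon e_i$ for small $\epsilon>0$.

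By Propositions~\ref{normal-form} and~\ref{ample}, $W$ has a full balanced extension, which we now call $V$, with a nef $\QQ$-divisor whose restriction lies in $U$. After adding a small ample divisor and rescaling, we get an ample $\QQ$-divisor $D$ on $V$ such that
\begin{equation}\label{polarization}
K_W+D|_W\equiv\pi^*\phi^*B+\sum b_iE_i,\qquad b_i>0,\quad B\text{ ample}.
\end{equation}
This class is pseudo-effective and not big.

\textit{Step 2: The Minimal Model Program of $V$.} The divisors $K_V$, $K_V+W$ and $-W$ are positive multiples of each other up to $\QQ$-linear equivalence. Run the $K_V$-MMP with scaling of $D$. It ends with a variety $V'$ with canonical singularities and a contraction of fiber type $V'\la S'$. Every step is positive on $W$, so $W$ is not contracted. Let $W'\subset V'$ be its birational transform. It is ample over $S'$, and $kK_{V'}+(k+1)W'\sim 0$.

The program is also an MMP for the plt pair $(V,W)$. Hence $(V',W')$ is plt and $W'$ is normal~\cite[Proposition 5.51]{KM98}. The last scaling threshold gives a number $\lambda>0$ such that $K_{V'}+W'+\lambda D'$ is nef and numerically trivial over $S'$, and
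\begin{equation}\label{defects}
0\leq\delta(K_V+W+\lambda D)\leq\delta(K_V+W).
\end{equation}
The second inequality holds because $D$ is nef.

By Lemma~\ref{not-finite}(1), the fibers of $V'\la S'$ have dimension at least $2$. Hence $W'\la S'$ is surjective with connected fibers of positive dimension. Therefore
\[
N=(K_{V'}+W'+\lambda D')|_{W'}
\]
is nef and not big.

\textit{Step 3: Restriction to $W$.} Choose a common resolution of $V$ and $V'$ on which the birational transform $\tilde W$ of $W$ is smooth. Let $p\colon\tilde W\la W$ and $q\colon\tilde W\la W'$ be the induced maps. The divisors in~\eqref{defects} do not contain $\tilde W$. By adjunction,
\[
p^*K_W=q^*(K_{W'}+\operatorname{Diff})+\delta(K_V+W)|_{\tilde W},
\]
where the different $\operatorname{Diff}$ is effective.

Let $\Gamma\subset\tilde W$ be a prime divisor that is not $q$-exceptional. Its discrepancy over $W$ is minus the sum of its coefficients in $\operatorname{Diff}$ and in $\delta(K_V+W)|_{\tilde W}$. Since $W$ is smooth, both coefficients are zero and $\Gamma$ is not $p$-exceptional. Thus $\operatorname{Diff}=0$ and $W\dashrightarrow W'$ is a birational contraction. Moreover, by~\eqref{defects},
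\begin{equation}\label{zariski}
p^*(K_W+\lambda D|_W)\equiv q^*N+F,
\end{equation}
where $F$ is effective and $q$-exceptional.

\textit{Step 4: $W'\cong Y$.} By~\eqref{zariski}, $K_W+\lambda D|_W$ is pseudo-effective and not big. Since $D|_W$ is ample, only one value of $\lambda$ has this property. So $\lambda=1$ by~\eqref{polarization}. Put $r=\pi p$. Computing $N_\sigma$ from~\eqref{polarization} and from~\eqref{zariski}, we get
\[
F=p^*\sum b_iE_i,\qquad q^*N\equiv r^*\phi^*B .
\]
Hence every $E_i$ is contracted by $W\dashrightarrow W'$, and every $r$-exceptional divisor is $q$-exceptional.

Let $M$ be ample on $W'$, and write $r_*q^*M\equiv-\alpha K_Y+\phi^*B_1$. This class is big, so $\alpha>0$. For $j\gg 0$, both $M_1=M+jN$ and $M_2=r_*q^*M_1\equiv-\alpha K_Y+\phi^*(B_1+jB)$ are ample. The divisor $Z=r^*M_2-q^*M_1$ is exceptional for both $r$ and $q$. Since $-Z$ is $r$-nef and $Z$ is $q$-nef, the negativity lemma gives $Z=0$. Hence $r$ and $q$ contract the same curves, and $W'\cong Y$.

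The curves contracted by $Y\la S'$ have degree zero on $N\equiv\phi^*B$, so they are contracted by $\phi$. Since $\rho(Y/S)=1$, it follows that $S'\cong S$.

\textit{Step 5: Smoothness.} Since $(V',Y)$ is plt and $\operatorname{Diff}=0$, the variety $V'$ is smooth at the codimension one points of $Y$. Let $P$ be a smooth point of $Y$. Let $V^\sharp\la V'$ be the local index one cover of the divisor $Y$ at $P$, and let $Y^\sharp$ be the preimage of $Y$. The pair $(V^\sharp,Y^\sharp)$ is plt~\cite[Proposition 5.20]{KM98}, so $Y^\sharp$ is normal. The map $Y^\sharp\la Y$ is \'etale in codimension one, and hence \'etale by purity. There is only one point over $P$, so the cover has degree one. Therefore $Y$ is Cartier at $P$, and $V'$ is smooth at $P$. This proves the first assertion of the theorem.

\textit{Step 6: Proof of (1).} Suppose that $X$ is rational, and take $Y=\PP^n$ with $S$ a point. Then $Y$ is an ample Cartier divisor on $V'$ with normal bundle $\sheaf(-kK_Y)=\sheaf(e)$, where $e=k(n+1)$. By~\cite[Theorem 1]{Bad82}, a normal complex projective variety that contains $\PP^n$, $n\geq 2$, as an ample Cartier divisor with normal bundle $\sheaf(e)$ is the cone $\PP(1,\dots,1,e)$. The blow up of its vertex has discrepancy
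\[
\frac{n+1}{e}-1=\frac1k-1<0 .
\]
This is impossible because $V'$ has canonical singularities.

\textit{Step 7: Proof of (2) and (3).} Let $T\subset Q$ be the fibers of $Y\subset V'$ over a general point of $S$, and suppose that $\dim T\leq 2$. Then $T$ is smooth and ample, $Q$ is canonical and smooth along $T$, and $A=-(K_Q+T)$ satisfies
\[
T\sim kA,\qquad -K_Q\sim(k+1)A,\qquad A|_T\sim -K_T .
\]
Let $\mathcal R=\bigoplus_{m\geq 0}H^0(Q,mA)$, and let $s\in\mathcal R_k$ be the equation of $T$. Kawamata--Viehweg vanishing gives $H^1(Q,jA)=0$ for $j\geq -k$. Hence $\mathcal R/s\mathcal R$ is the anticanonical ring $\mathcal S$ of $T$.

Suppose that $\mathcal S$ has a presentation in which all relations have degree less than $k$. Lift its generators to $\mathcal R$. The relations still hold, because $s\mathcal R$ is zero in degrees less than $k$. We get a surjection $\mathcal S[s]\la\mathcal R$ of domains of the same dimension, which must be an isomorphism. Hence $Q\setminus T$ is the affine cone over $(T,-kK_T)$. The exceptional divisor of the standard resolution of this cone has discrepancy $1/k-1<0$, a contradiction.

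Therefore every presentation of $\mathcal S$ has a relation of degree at least $k$. If $T$ is $\PP^1$ or a del Pezzo surface of degree at least $4$, then $\mathcal S$ is defined by quadrics. If $T$ is a del Pezzo surface of degree $3$, $2$ or $1$, then $\mathcal S$ is defined by one relation of degree $3$, $4$ or $6$, respectively. This gives (2) and (3). \qed

\section{The singular case.}

\begin{theorem}\label{singular}
Let $V$ be a normal projective 4-fold, let $X\subset V$ be a rationally connected prime divisor, and let $k\geq 2$. Suppose that $V\setminus X$ has canonical singularities, and that at each point of $X$ the pair $X\subset V$ is analytically one of the following.
\begin{enumerate}
\item[(a)] A smooth or terminal quotient point
\[
(y=0)\subset\CC^4_{x_1,x_2,x_3,y}/\mathbb Z_r(1,a,r-a,b),\qquad \gcd(a,r)=1 .
\]
\item[(b)] An isolated $cA_{m-1}$ point
\[
(uv=g(z,w))\subset\CC^4,\qquad 2\leq m=\operatorname{mult}_0g\leq k .
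\]
\end{enumerate}
Suppose that $\operatorname{Pic}(V)_{\QQ}\la\operatorname{Cl}(X)_{\QQ}$ is surjective, and that some $R\in|kK_V+(k+1)X|$ does not contain $X$. Then all the conclusions of Theorem~\ref{main} hold for $X$.
\end{theorem}

\begin{proof}
We resolve $X$ by weighted blow ups $h\colon V_1\la V$ of points. These are projective, because they are blow ups of ideals of finite colength. Let $E$ be the exceptional divisor and let $X_1$ be the birational transform of $X$. Then
\[
kK_{V_1}+(k+1)X_1\sim h_*^{-1}R+\nu E,
\]
where
\[
\nu=k\,a(E,V)-(k+1)\operatorname{ord}_EX+\operatorname{ord}_ER
\]
is the order along $E$ of a rational $k$-canonical form. In particular $\nu$ is an integer. We will check that $\nu\geq 0$, that $E\cap X_1$ is irreducible, and that the assumptions on the singularities are preserved. Then $X_1\subset V_1$ satisfies all the hypotheses of the theorem.

\textit{Case 1: A point of type} (b). Give $u,v,z,w$ the weights $1,m-1,1,1$. Then
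\[
\nu\geq k(m+1)-(k+1)m=k-m\geq 0 .
\]
The surface $E\cap X_1$ is given by $uv=g_m(z,w)$, where $g_m$ is the leading form of $g$, and it is irreducible.

In the $u$-chart, $V_1$ and $X_1$ are smooth. The $v$-chart is $\CC^4/\mathbb Z_{m-1}(1,-1,1,1)$, and there $X_1$ is given by $u=g(vz,vw)/v^m$. This is of type (a). In the $z$-chart, $V_1$ is smooth and $X_1$ is given by $uv=g(z,zw)/z^m$. The right hand side defines the birational transform of the reduced plane curve $g=0$, whose points have multiplicity at most $m$. The $w$-chart is similar. By the resolution of plane curves, finitely many such steps remove all points of type (b).

\textit{Case 2: A point of type} (a) \textit{with $r>1$.} Choose $0<a<r$ and $0<b\leq r$, and blow up with weights $e_0=\frac1r(1,a,r-a,b)$. Then $a(E,V)=(1+b)/r$ and $\operatorname{ord}_EX=b/r$. Hence
\[
\nu\geq\frac{k-b}{r}>-1,
\]
and so $\nu\geq 0$. The map $X_1\la X$ is the Kawamata blow up~\cite{Kaw96}. Its exceptional divisor is irreducible, and the new points of $X_1\subset V_1$ are of type (a), with indices $1$, $a$ or $r-a$.

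It remains to show that $V_1$ is canonical along $E$. This is a toric question. Let $e_1,\dots,e_4$ be the standard basis, and let a bar denote projection to the first three coordinates. Let $\psi$ be the piecewise linear function on the fan of $X_1$ that equals $1$ at $\bar e_0,\dots,\bar e_3$. It is convex, because the coordinates of $\bar e_0$ add up to more than $1$. It is at least $1$ on nonzero lattice points, because $X_1$ is terminal.

Let $u=\sum\lambda_je_j$ be a nonzero lattice point of a cone of $V_1$, written in terms of the generators of that cone. If $\bar u\neq 0$, then $\sum\lambda_j\geq\psi(\bar u)\geq 1$. If $\bar u=0$, then $u$ is a positive integer multiple of $e_4$. Hence $V_1$ is canonical. Since the indices decrease, finitely many such steps remove all points of index $r>1$.

We may now assume that $X$ is smooth and that $V$ is smooth along $X$. The remaining singularities of $V$ are canonical. Hence a projective resolution of $V$ that is an isomorphism near $X$ satisfies the hypotheses of Theorem~\ref{main}.
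\end{proof}

\begin{corollary}
Let $X\subset V$ be one of the hypersurfaces below. Suppose that $X$ is terminal, $\QQ$-factorial, of Picard number one, and quasi-smooth at the singular points of $V$. Suppose that all of its other singular points are of the indicated types. Then the conclusion in the last column holds.
\[
\begin{array}{l|c|l|l}
X\subset V & k & \text{singularities} & \text{conclusion}\\ \hline
X_4\subset\PP(1,1,1,1,2) & 2 & cA_1 & \text{not rational}\\
X_6\subset\PP(1,1,1,2,3) & 3 & cA_1,\ cA_2 & \text{not birational to a conic bundle}\\
X_4\subset\PP^4 & 4 & cA_1,\dots,cA_3 & \text{not birational to a conic bundle}\\
X_6\subset\PP(1,1,1,1,3) & 6 & cA_1,\dots,cA_5 & \text{not birational to a conic bundle}\\
X_7\subset\PP(1,1,1,2,3) & 7 & cA_1,\dots,cA_6 & \text{birationally solid}
\end{array}
\]
\end{corollary}

\begin{proof}
In each case $X$ is Fano, and hence rationally connected. Moreover, $V$ is terminal and $kK_V+(k+1)X\sim 0$. Now apply Theorem~\ref{singular}.
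\end{proof}

\begin{corollary}
Let $X\la\PP^1$ be a Mori fiber space whose general fiber is a del Pezzo surface of degree $d=1$, $2$ or $3$, and put $k=6$, $4$ or $3$, respectively. Suppose that $X$ is a hypersurface of fiber degree $k$ in the smooth locus of a toric bundle $V\la\PP^1$ with fiber $\PP(1,1,2,3)$, $\PP(1,1,1,2)$ or $\PP^3$, respectively. Suppose that all singular points of $X$ are of type $cA_j$ with $j<k$, and that
\[
(-K_X)^3\leq 2d .
\]
Then $X$ is birational neither to a conic bundle nor to a Mori fibration in del Pezzo surfaces of degree greater than $d$. In particular it is not rational.
\end{corollary}

\begin{proof}
Let $F$ be a fiber of $V\la\PP^1$ and put $A=-(K_V+X)$. Write $X\sim kA+lF$. Then $kK_V+(k+1)X\sim lF$. The 3-fold $X$ is rationally connected, $V$ is terminal, and $\operatorname{Cl}(X)_{\QQ}$ is spanned by $A$ and $F$. By Theorem~\ref{singular}, it suffices to show that $l\geq 0$.

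Let $w_i$ be the weights of the four fiber coordinates, so that $\sum w_i=k+1$, and let $w_iA+a_iF$ be their classes. The formula for $K_V$ gives $\sum a_i=l-2$. Since $X$ avoids the singular locus of $V$, we have $a_i/w_i=l/k$ whenever $w_i>1$. Hence
\[
\sum\frac{a_i}{w_i}=l-2-\frac lk\sum(w_i-1)=\frac{3l}{k}-2 .
\]
The relations $\prod(w_iA+a_iF)=0$ and $A^3\cdot F=d/k$ now give
\[
(-K_X)^3=A^3\cdot(kA+lF)=2d\Bigl(1-\frac lk\Bigr).
\]
Therefore $l\geq 0$ if and only if $(-K_X)^3\leq 2d$.
\end{proof}

\end{document}
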